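\documentclass[a4paper,oneside]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}

\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dist}{dist}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\IQ}{\mathbb{Q}}
\newcommand{\Qbar}{\overline{\IQ}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\hp}{h_{\mathbb{P}}}
\newcommand{\hgcd}{h_{\gcd}}
\newcommand{\oa}{\mathrm{oa}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cE}{\mathcal{E}}
\renewcommand{\subset}{\subseteq}
\renewcommand{\supset}{\supseteq}

\begin{document}

\title[Bounded Height for Powers]{Bounded Height for Powers on Subvarieties
of Tori and Greatest Common Divisors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $V$ and $W$ be subvarieties of an algebraic torus, defined over the
algebraic numbers. When $V$ is a curve, Amoroso, Masser, and Zannier showed
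that the isolated solutions of $x\in V$, $x^n\in W$ have height bounded
independently of $n$. We prove this in all dimensions. Our bound is effective,
polynomial in the degrees, and linear in the heights of defining equations.
Away from the anomalous locus of $V$ the target $W$ may move with $x$. The
method also yields a version of the Bugeaud--Corvaja--Zannier bound for
greatest common divisors that is effective and uniform in the point.
\end{abstract}
\keywords{Heights, algebraic tori, Absolute Siegel Lemma, greatest common divisors}
\subjclass[2020]{Primary: 11G50, secondary: 11D61, 11J25, 14G40}
\maketitle

\section{Introduction}

Suppose $V$ and $W$ are Zariski closed subsets of the torus $\Gm^r$, defined
over $\Qbar$. We identify varieties with their sets of algebraic points. For
$n\ge 1$ let $[n]$ be the map $x\mapsto x^n=(x_1^n,\ldots,x_r^n)$. We study the
absolute logarithmic Weil height $h(x)$ of the points of
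\begin{equation}
\label{eq:intersection}
V\cap[n]^{-1}(W)=\{x\in V: x^n\in W\}
\end{equation}
as $n$ varies. Our conventions on heights are given in Section
\ref{sec:construction}.

Beukers \cite{Beukers} showed that the roots of $t^n+(1-t)^n=1$, $n\ge 2$, have
height bounded independently of $n$. Amoroso, Masser, and Zannier proved a
far-reaching generalization for equations that depend on one parameter. By
their Corollary 1.3 \cite{AMZ}, if $V$ is an irreducible \emph{curve}, then the
height is bounded on (\ref{eq:intersection}), uniformly over all $n$ with
$[n](V)\not\subset W$. As they explain, this does not follow from Habegger's
Bounded Height Theorem \cite{BHC}, because the product $V\times W$ is covered
by anomalous subvarieties.

Our purpose is to settle the corresponding problem for any number of
parameters. For fixed $V$ and $W$, the arithmetic B\'ezout Theorem bounds the
height of an isolated point of (\ref{eq:intersection}) by $O(n^{\dim V})$. We
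replace this by a constant, with no hypothesis on $V$ or $W$.

A closed subset of $\Gm^r$ is said to be \emph{of type $(d,H)$} if it is cut
out by polynomials of degree at most $d$ and projective height at most $H$.
Throughout, $d\ge 2$ is an integer, $H_V,H_W\ge 0$, and $\kappa$ is an
effectively computable constant that depends only on $r$.

\begin{theorem}
\label{thm:isolated}
Let $V,W\subset\Gm^r$ be of types $(d,H_V)$ and $(d,H_W)$, and let $n\ge 1$. If
$x$ is an isolated point of $V\cap[n]^{-1}(W)$, then
\begin{equation}
\label{eq:mainbound}
h(x)\le d^{\kappa}\left(1+H_V+\frac{H_W}{n}\right).
\end{equation}
\end{theorem}

For example, the isolated solutions of
\begin{equation*}
s^n+t^n+(1-s-t)^n=1,\qquad (1+s)^n+(1+t)^n=(s-t)^n
\end{equation*}
at which the six bases are non-zero have height bounded independently of $n$.
By Northcott's Theorem only finitely many of them have a given degree over
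$\IQ$, all $n$ taken together. The linear dependence on $H_V$ and on $H_W/n$ in
(\ref{eq:mainbound}) is best possible, as one sees by taking $V$ or $W$ to be a
point.

Apart from \cite{AMZ}, the closest results known to us also concern curves.
Bays and Habegger \cite[Lemma 6]{BaysHabegger} treated a curve $V=W$ by means
of R\'emond's Vojta inequality \cite{Remond}. Barroero, Dill, and K\"uhne
\cite{BDK} recently proved a strong height inequality for two curves in an
abelian variety of dimension at least $3$.

Theorem \ref{thm:isolated} also controls the components of positive dimension.

\begin{corollary}
\label{cor:components}
Let $V,W,$ and $n$ be as in Theorem \ref{thm:isolated}. The points that satisfy
(\ref{eq:mainbound}) are Zariski dense in every irreducible component of
$V\cap[n]^{-1}(W)$.
\end{corollary}

In \cite{AMZ} the target $W$ may move with the point $x$. In higher dimension
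this requires a hypothesis. Let $V\subset\Gm^3$ be given by $x_1+x_2=1$ and
consider the equations
\begin{equation}
\label{eq:example}
x_1^n=x_3,\qquad x_2^n=1-x_3
\end{equation}
on $V$. They have finitely many solutions for each $n\ge 10$. The polynomial
$t^n+(1-t)^n-1$ has no triple root, so there is a solution for which $x_1$ is
not $0$, $1$, or a primitive sixth root of unity. Zagier \cite{Zagier} showed
that then $h(x_1)+h(x_2)\ge 0.24$. So $h(x_3)$ grows linearly in $n$. The same
example shows that $[n]$ cannot be replaced by an arbitrary isogeny in Theorem
\ref{thm:isolated}.

The open set $V^{\oa}$ of Bombieri, Masser, and Zannier \cite{BMZ} provides a
suitable hypothesis. Let $V$ be irreducible. An irreducible subvariety
$Z\subset V$ of positive dimension is \emph{anomalous} if it lies in a coset
$C$ of an algebraic subgroup with $\dim Z>\dim V+\dim C-r$. One obtains
$V^{\oa}$ by removing all anomalous subvarieties from $V$.

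\begin{theorem}
\label{thm:oa}
Let $V,W\subset\Gm^r$ be of types $(d,H_V)$ and $(d,H_W)$, with $V$ irreducible
and $\dim V+\dim W\le r$. If $n\ge d^{\kappa}$, $x\in V^{\oa}$, and $x^n\in W$,
then (\ref{eq:mainbound}) holds.
\end{theorem}

\begin{corollary}
\label{cor:moving}
Let $V\subset\Gm^r$ be irreducible and let $G_1,\ldots,G_s$ be polynomials over
$\Qbar$ in $2r$ variables. For $x\in V$ let $W_x\subset\Gm^r$ be the set of $y$
with $G_1(x,y)=\cdots=G_s(x,y)=0$. There is an effectively computable $c$ with
the following property. If $x\in V^{\oa}$, if $\dim V+\dim W_x\le r$, and if
$x^n\in W_x$ for some $n\ge c$, then $h(x)\le c$.
\end{corollary}

We outline the proofs of Theorems \ref{thm:isolated} and \ref{thm:oa}. Put
$y=x^n$. In Section \ref{sec:construction} we replace $V$ and $W$ by
subvarieties $V_0\ni x$ and $W_0\ni y$ on which these two points satisfy no
further equation of small degree and height. We then use Zhang's Absolute
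Siegel Lemma \cite{Zhang} to find a relation
\begin{equation*}
A_0+A_1Y_i^{\ell}+\cdots+A_gY_i^{g\ell}=0
\end{equation*}
on $V_0\times W_0$. Up to a common monomial factor, the $A_j$ are polynomials
in $X_1^n/Y_1,\ldots,X_r^n/Y_r$ whose coefficients have degree less than $n$ in
each of $X_1,\ldots,X_r$. These quotients equal $1$ at $(x,y)$. So the values
of the $A_j$ and of their derivatives of order less than $n$ contribute only
$O(nh(x))$ to the height, however large $\ell$ is. On the other hand,
$h(y_i^\ell)=\ell nh(x_i)$. This bounds $h(x)$ unless all these values vanish,
a possibility that we exclude in Section \ref{sec:multiplicity}.

Working with two points of very different heights is the strategy of Vojta
\cite{Vojta} and Faltings \cite{Faltings}, developed further by R\'emond
\cite{Remond} and Dill \cite{Dill}. We do not invoke their inequalities. The
multiplicity estimates of Section \ref{sec:multiplicity} are rough forms of
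Roth's Lemma and of Faltings's Product Theorem, and we prove them with
resultants. Habegger \cite{Quasi} compared the heights of the two coordinates
on a plane curve by specializing a relation $AY^m=B$ found with the Absolute
Siegel Lemma. We use this device and his formulation of the lemma. Our count of
monomials by valuations goes back to Bieri and Groves \cite{BieriGroves};
tropical degree computations were used for bounded height problems in
\cite{EffectiveBHC}.

Bugeaud, Corvaja, and Zannier \cite{BCZ} proved that
$\gcd(a^n-1,b^n-1)\le e^{\epsilon n}$ for all large $n$ if the integers
$a,b\ge 2$ are multiplicatively independent. This was extended to finitely
generated groups and to more general subvarieties by Corvaja and Zannier
\cite{CZ} and by Levin \cite{Levin}. These results rest on the Subspace
Theorem. They are ineffective and the group must be fixed in advance; see
\cite{CZ26} for a recent discussion.

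Our method gives an effective estimate in which the point varies. Let
$y\in\Gm^r$ and $W$ be defined over a number field $K$. With the weights
$\omega_v$ from Section \ref{sec:construction} we put
\begin{equation*}
\dist_v(y,W)=\inf_{w\in W(\overline{K_v})}\max_i\left|\frac{y_i}{w_i}-1\right|_v
\quad\text{and}\quad
\hgcd(y,W)=-\sum_v\omega_v\log\min\{1,\dist_v(y,W)\}.
\end{equation*}
The sum runs over all places of $K$ and does not depend on the choice of $K$.
If the $y_i$ are integers, not all $1$, and if $W$ is the unit element, then it
is at least $\log\gcd(y_1-1,\ldots,y_r-1)$.

\begin{theorem}
\label{thm:gcd}
Let $V,W\subset\Gm^r$ be of types $(d,H_V)$ and $(d,H_W)$, with $V$ irreducible
and $\dim V+\dim W<r$. Let $0<\epsilon\le 1$. If $x\in V^{\oa}$,
\begin{equation*}
n\ge (d/\epsilon)^{\kappa},\quad\text{and}\quad
h(x)\ge (d/\epsilon)^{\kappa}\left(1+H_V+\frac{H_W}{n}\right),
\end{equation*}
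then $\hgcd(x^n,W)\le\epsilon nh(x)$.
\end{theorem}

\begin{corollary}
\label{cor:integers}
Let $r\ge 2$ and $0<\epsilon\le1$. Let $a_1,\ldots,a_{r-1}$ be positive integers
and $b=1+a_1+\cdots+a_{r-1}$. If $n$ and $\log b$ are both at least
$(2/\epsilon)^\kappa$, then
\begin{equation*}
\gcd(a_1^n-1,\ldots,a_{r-1}^n-1,b^n-1)\le b^{\epsilon n}.
\end{equation*}
\end{corollary}

For $r=2$ this bounds $\gcd(a^n-1,(a+1)^n-1)$. Theorem \ref{thm:gcd} is uniform
over all number fields. It does not make \cite{BCZ} effective, since for a
fixed $x$ we cannot let $\epsilon$ tend to $0$.

We have made no attempt to optimize $\kappa$, and the value that comes out of
the proof is very large. We do not treat abelian varieties, nor the
non-isotrivial families asked about in \cite{AMZ}.

\section{Construction of the Auxiliary Relation}
\label{sec:construction}

We first fix notation; for background on heights we refer to Chapter 1 of
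\cite{BG}. The letter $K$ denotes a number field that contains the algebraic
numbers under discussion. For a place $v$ of $K$ we let $|\cdot|_v$ extend the
usual real or $p$-adic absolute value of $\IQ$, and we put
$\omega_v=[K_v:\IQ_v]/[K:\IQ]$. For $t\ge 1$ we set $\delta_v(t)=t$ if $v$ is
infinite and $\delta_v(t)=1$ otherwise.

For a tuple $a$ of elements of $K$ let $|a|_v$ be the largest absolute value of
an entry. Its height and, if $a\ne0$, its projective height are
\begin{equation*}
h(a)=\sum_v\omega_v\log\max\{1,|a|_v\}\quad\text{and}\quad
\hp(a)=\sum_v\omega_v\log|a|_v.
\end{equation*}
The projective height is invariant under scaling. We have $\hp(a)\le h(a)$,
with equality if some entry is $1$. We also let $\|a\|_v$ be the sum of the
absolute values of the entries if $v$ is infinite, and $\|a\|_v=|a|_v$ if $v$
is finite. This notation applies to polynomials, and to matrices of
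polynomials, through the tuple of all their coefficients. The norm
$\|\cdot\|_v$ is submultiplicative, and the norm of a determinant is at most
the product of the norms of its rows.

We write $X=(X_1,\ldots,X_r)$, $Y=(Y_1,\ldots,Y_r)$, and $X_I=(X_i)_{i\in I}$.
Multi-index notation is used for monomials, with $|\alpha|=\sum_i\alpha_i$ and
$\one=(1,\ldots,1)$. Tuples are multiplied and divided coordinatewise.

\emph{The constants implied by $O(\cdot)$, and the positive integers
$\lambda_0,c_0,c_1,c_2$ below, are effectively computable and depend only on
$r$.} The parameter $D$ is always at least $2$, so $D^{O(1)}$ absorbs constant
factors. The parameters $H$ and $H'$ are at least $1$.

\begin{lemma}
\label{lem:basic}
Let $F$ be a non-zero polynomial over $\Qbar$ in $s$ variables.
\begin{enumerate}
\item[(i)] If $s=1$ and $F(z)=0$, then $h(z)\le\hp(F)+\log 2$.
\item[(ii)] If $F=\prod_iF_i$, then $\sum_i\hp(F_i)\le\hp(F)+s\deg F$.
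\end{enumerate}
\end{lemma}
\begin{proof}
If $f$ is the leading coefficient in (i), then
$\max\{1,|z|_v\}\le\delta_v(2)|F|_v/|f|_v$, and we sum over $v$. Part (ii) is
Gelfond's inequality \cite[Theorem 1.6.13]{BG}.
\end{proof}

\begin{lemma}
\label{lem:siegel}
Let $\mathcal{A}$ be an $M\times N$ matrix over $\Qbar$ with $N\ge 2M\ge 2$.
There is a non-zero $a\in\Qbar^N$ with $\mathcal{A}a=0$ and
$h(a)\le h(\mathcal{A})+\log N$.
\end{lemma}
\begin{proof}
We may suppose that $\mathcal{A}\ne0$ and, after deleting rows, that
$\mathcal{A}$ has rank $M$. Zhang's Absolute Siegel Lemma \cite{Zhang},
\cite[Lemme 4.7]{DP}, in the form of \cite[Lemma 2]{Quasi}, gives a non-zero
solution with
\begin{equation*}
\hp(a)\le\frac{M}{N-M}\left(\frac12\log N+\hp(\mathcal{A})\right)
+\frac12\log(N-M).
\end{equation*}
We scale it so that one entry is $1$.
\end{proof}

Let $Z\subset\Gm^r$ be irreducible and closed. A \emph{$(D,H)$-chart} of $Z$
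consists of a set $I\subset\{1,\ldots,r\}$ such that $X_I$ is a transcendence
basis of $\Qbar(Z)$ and, for each $j\notin I$, a non-zero polynomial
$P_j\in\Qbar[X_I,X_j]$ that vanishes on $Z$ and satisfies
\begin{equation*}
\deg P_j\le D\quad\text{and}\quad h(P_j)\le 2DH.
\end{equation*}
The chart is \emph{regular at} $z\in Z$ if
$(\partial P_j/\partial X_j)(z)\ne0$ for all $j\notin I$. The next lemma
provides the elimination theory that we need.

\begin{lemma}
\label{lem:elimination}
Let $Z$ have a $(D,H)$-chart with set $I$, in the variables $X$. Let $Z'$ have
a $(D,H')$-chart with set $J$, in the variables $Y$. For integers $e,e'\ge0$
let $\mathcal{P}$ be the space of $A\in\Qbar[X,Y]$ with $\deg_XA\le e$ and
$\deg_YA\le e'$.
\begin{enumerate}
\item[(i)] There is a system of at most
$D^{O(1)}(e+1)^{\dim Z}(e'+1)^{\dim Z'}$ homogeneous linear equations in the
coefficients of $A\in\mathcal{P}$, all of whose solutions vanish on
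$Z\times Z'$. Its matrix has height at most $D^{O(1)}(eH+e'H')$.
\item[(ii)] Suppose $A\in\mathcal{P}$ does not vanish identically on
$Z\times Z'$. There is a non-zero $F\in\Qbar[X_I,Y_J]$ that agrees on
$Z\times Z'$ with a multiple of $A$ by a polynomial, such that
\begin{gather*}
\deg_XF\le D^{O(1)}e,\qquad \deg_YF\le D^{O(1)}e',\\
\hp(F)\le D^{O(1)}(1+\hp(A)+eH+e'H').
\end{gather*}
\end{enumerate}
\end{lemma}
\begin{proof}
Let $P_j$ and $Q_j$ be the polynomials of the two charts. Note that $P_j$ has
positive degree in $X_j$, and $Q_j$ has positive degree in $Y_j$. We adjoin the
remaining variables to $\Qbar(X_I,Y_J)$ and divide by the ideal generated by
all $P_j$ and $Q_j$. The result is an algebra $\mathcal{B}$ of dimension
$s\le D^{2r}$ over $\Qbar(X_I,Y_J)$. It has the usual basis of monomials, and
it maps to the function field of $Z\times Z'$.

Let $f\in\Qbar[X_I]$ be the product of the leading coefficients of the $P_j$,
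where $P_j$ is viewed as a polynomial in $X_j$. Consider the matrices of
multiplication by $f,fX_1,\ldots,fX_r$ on $\mathcal{B}$. Up to sign and a
factor $X_i$, each non-zero entry is a product of one coefficient from each
$P_j$. So the entries lie in $\Qbar[X_I]$ and have degree at most $rD+1$. Each
matrix has norm at most
\begin{equation*}
\rho_v=\delta_v(s^2)\prod_{j\notin I}\max\{1,\|P_j\|_v\},\quad\text{and}\quad
\sum_v\omega_v\log\rho_v\le D^{O(1)}H.
\end{equation*}
We define $\tilde f$ and $\tilde\rho_v$ in the same way from the $Q_j$.

For $A\in\mathcal{P}$ let $\mathcal{M}(A)$ be the matrix of multiplication by
$\tilde A=f^e\tilde f^{e'}A$. If $A$ is a monomial, then $\tilde A$ is a
product of $e$ factors taken from $f,fX_1,\ldots,fX_r$ and $e'$ factors taken
from $\tilde f,\tilde fY_1,\ldots,\tilde fY_r$. So for any $A$ the entries of
$\mathcal{M}(A)$ lie in $\Qbar[X_I,Y_J]$. They have degree at most $(rD+1)e$ in
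$X$, degree at most $(rD+1)e'$ in $Y$, and norm at most
$\theta_v=\|A\|_v\rho_v^e\tilde\rho_v^{e'}$.

The condition $\mathcal{M}(A)=0$ is a linear system of the size and height
stated in (i). It implies that $A=0$ in $\mathcal{B}$, and hence on
$Z\times Z'$.

For (ii) we scale $A$ so that one coefficient is $1$. Let $F$ be the lowest
non-zero coefficient of the characteristic polynomial of $\mathcal{M}(A)$. This
polynomial annihilates $\tilde A$, which is a non-zero element of the function
field of $Z\times Z'$. After cancelling a power of $\tilde A$ we find that $F$
is a multiple of $\tilde A$ on $Z\times Z'$. Now $F$ is a signed sum of at most
$2^ss!$ products of at most $s$ entries of $\mathcal{M}(A)$. This gives the
degree bounds and $|F|_v\le\delta_v(2^ss!)\theta_v^s$. The height bound follows
because $\sum_v\omega_v\log\|A\|_v\le\hp(A)+r(e+e')$.
\end{proof}

Next we look for the smallest subvariety of controlled size that contains a
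given irreducible closed $Z\subset\Gm^r$. A set $I$ is called
\emph{$(D,H)$-free on $Z$} if no non-zero polynomial in $X_I$ of degree at most
$D$ and projective height at most $DH$ vanishes identically on $Z$. Let
$\lambda\ge2$ be an integer. We say that $D$ is \emph{$\lambda$-stable for
$(Z,H)$} if each set that is $(D,H)$-free on $Z$ is also $(D^\lambda,H)$-free
on $Z$.

\begin{lemma}
\label{lem:locus}
There is $\lambda_0\ge 2$ such that the following holds for all
$\lambda\ge\lambda_0$.
\begin{enumerate}
\item[(i)] Given an integer $D_0\ge2$ and at most three pairs $(Z,H)$, there is
an integer $D$ with $D_0\le D\le D_0^{\lambda^{3\cdot2^r}}$ that is
$\lambda$-stable for all of them.
\item[(ii)] Let $D$ be $\lambda$-stable for $(Z,H)$. There is an irreducible
closed $Z_0\supset Z$ with a $(D,H)$-chart that is regular at some point of $Z$
and whose set $I$ is $(D^\lambda,H)$-free on $Z$. Every closed set of type
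$(D^{\lambda/2},D^{\lambda/2}H)$ that contains $Z$ also contains $Z_0$.
\end{enumerate}
\end{lemma}
\begin{proof}
The total number of free sets for the given pairs is positive and at most
$3\cdot2^r$. It does not increase with $D$. So it takes the same value at two
consecutive members of the sequence $D_0^{\lambda^k}$, $0\le k\le3\cdot2^r$.
This proves (i).

For (ii) let $I$ be a maximal $(D,H)$-free set and let $j\notin I$. Some
non-zero $P\in\Qbar[X_I,X_j]$ with $\deg P\le D$ and $h(P)\le DH$ vanishes on
$Z$. Its leading coefficient with respect to $X_j$ does not vanish on $Z$,
because $I$ is free. So there is a least $k\ge0$ for which
$\partial^{k+1}P/\partial X_j^{k+1}$ does not vanish on $Z$. We put
$P_j=k!^{-1}\partial^kP/\partial X_j^k$. It vanishes on $Z$ and has height at
most $DH+D\log2\le2DH$.

Choose $z\in Z$ at which no $\partial P_j/\partial X_j$ vanishes. The common
zero set of the $P_j$ is \'etale at $z$ over the space with coordinates $X_I$.
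Hence exactly one of its irreducible components passes through $z$. This
component $Z_0$ contains $Z$, and $I$ together with the $P_j$ is a chart of it.

Suppose a polynomial of degree at most $D^{\lambda/2}$ and projective height at
most $D^{\lambda/2}H$ vanishes on $Z$ but not on $Z_0$. We apply Lemma
\ref{lem:elimination}(ii) to $Z_0\times\Gm^r$ with $e'=0$. It gives a non-zero
$F\in\Qbar[X_I]$ that vanishes on $Z$, with $\deg F\le D^{\lambda/2+O(1)}$ and
$\hp(F)\le D^{\lambda/2+O(1)}H$. If $\lambda_0$ is large, this contradicts the
fact that $I$ is $(D^\lambda,H)$-free.
\end{proof}

From now on we work in the following \emph{standard setting}. We are given
$x\in\Gm^r$, $n\ge1$, $H\ge1$, and $\lambda\ge\lambda_0$, and we put $y=x^n$.
The integer $D\ge 2$ is $\lambda$-stable for $(\{x\},H)$ and for $(\{y\},nH)$.
Lemma \ref{lem:locus}(ii) provides
\begin{itemize}
\item a variety $V_0\ni x$ of dimension $p$, with a $(D,H)$-chart that is
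regular at $x$ and has set $I$;
\item a variety $W_0\ni y$ of dimension $q$, with a $(D,nH)$-chart that has set
$J$.
\end{itemize}
We stress that the implied constants do not depend on $\lambda$, which will be
fixed last.

The hypotheses of our theorems are used mainly through the next lemma. For
$L\subset\{1,\ldots,r\}$ we regard $\IZ^L$ as a subgroup of $\IZ^r$.

\begin{lemma}
\label{lem:independent}
Assume one of the following.
\begin{enumerate}
\item[(a)] The point $x$ is isolated in $V_0\cap[n]^{-1}(W_0)$, and $t=p+q$.
\item[(b)] We have $x\in V^{\oa}$ for an irreducible closed $V\supset V_0$, and
$t=p+\min\{q,r-\dim V\}$.
\end{enumerate}
Then there is $L\subset\{1,\ldots,r\}$ with $\#L=t$, and for each integer
$k\ge1$ there is $B_k\subset\IZ^r\cap[0,n/k)^r$ with $\#B_k\ge n^p/k^r$, such
that the functions
\begin{equation}
\label{eq:monomials}
X^{n\alpha+\beta}Y^{-\alpha}\qquad(\alpha\in\IZ^L,\ \beta\in B_k)
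\end{equation}
are linearly independent on $V_0\times W_0$.
\end{lemma}
\begin{proof}
In this proof valuations are trivial on $\Qbar$ and take values in ordered
abelian groups. Elements with $\IZ$-linearly independent values are
algebraically independent. Conversely, finitely many algebraically independent
elements of a field have $\IZ$-linearly independent values for some valuation.
Indeed, we may take the lexicographic valuation on the subfield they generate
and extend it.

We claim that there are valuations $\nu$ of $\Qbar(V_0)$ and $\nu'$ of
$\Qbar(W_0)$ such that the homomorphism
\begin{equation*}
\phi(\alpha)=(\nu(X^\alpha),\nu'(Y^\alpha))\qquad(\alpha\in\IZ^r)
\end{equation*}
has rank at least $t$ and its first component has rank $p$.

In case (a) the point $(x,y)$ is isolated in its fiber under the morphism
$u=X^n/Y$ from $V_0\times W_0$ to $\Gm^r$. So $p+q$ of the functions $u_i$ are
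algebraically independent. We choose a valuation of $\Qbar(V_0\times W_0)$ for
which they have independent values, and we let $\nu$ and $\nu'$ be its
restrictions. The value of $u^\alpha$ is $n\nu(X^\alpha)-\nu'(Y^\alpha)$, so
$\phi$ has rank at least $p+q$. Its two components have ranks at most $p$ and
$q$, hence the first has rank $p$.

In case (b) we choose $\nu'$ such that $\alpha\mapsto\nu'(Y^\alpha)$ has rank
$q$. The kernel of this map lies in a subgroup $\Lambda\subset\IZ^r$ of rank
$\max\{r-q,\dim V\}$. The equations $X^\alpha=x^\alpha$ with $\alpha\in\Lambda$
define a coset of codimension at least $\dim V$. As $x\in V^{\oa}$, the point
$x$ is isolated in the intersection of this coset with $V_0$. Therefore, $p$ of
the functions $X^\alpha$ with $\alpha\in\Lambda$ are algebraically independent
on $V_0$. We choose $\nu$ such that they have independent values. Then the
kernel of $\phi$ has rank at most $\max\{r-q,\dim V\}-p=r-t$. The claim
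follows.

We pick $L$ with $\#L=t$ such that $\phi$ is injective on $\IZ^L$. The group
$\Gamma=\{\nu(X^\alpha):\alpha\in\IZ^r\}$ is free of rank $p$. So there are
$n^p$ vectors $\beta\in\IZ^r\cap[0,n)^r$ for which the $\nu(X^\beta)$ are
distinct modulo $n\Gamma$. We cut $[0,n)^r$ into $k^r$ half-open cubes of side
$n/k$. One cube contains at least $n^p/k^r$ of these vectors, and we obtain
$B_k$ on translating them by a suitable integral vector.

To the function (\ref{eq:monomials}) we attach the pair
$(n\nu(X^\alpha)+\nu(X^\beta),-\nu'(Y^\alpha))$. This pair determines $\beta$,
by reduction modulo $n\Gamma$, and then $\alpha$. It remains to note that
products $f_i\otimes g_i\in\Qbar(V_0)\otimes\Qbar(W_0)$ with distinct pairs
$(\nu(f_i),\nu'(g_i))$ are linearly independent. Indeed, take a linear
combination with non-zero coefficients and let $\gamma$ be the least
$\nu(f_i)$ in it. We reduce the first factor modulo the subspace where
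$\nu>\gamma$. The $g_i$ in the surviving terms have distinct values, so they
are linearly independent. Hence the combination is non-zero.
\end{proof}

In the situation of Lemma \ref{lem:independent}, and for an integer $m\ge1$, we
let $\cE(m,k)$ be the span in $\Qbar[X,Y]$ of the monomials
\begin{equation*}
X^{n\alpha+\beta}Y^{m\one-\alpha}\qquad
(\alpha\in\{0,\ldots,m\}^L,\ \beta\in B_k).
\end{equation*}
No non-zero element of $\cE(m,k)$ vanishes identically on $V_0\times W_0$. We
have
\begin{equation}
\label{eq:dimE}
(m+1)^t\frac{n^p}{k^r}\le\dim\cE(m,k)\le(m+1)^rn^r,
\end{equation}
and each $A\in\cE(m,k)$ satisfies
\begin{equation}
\label{eq:degE}
\deg_XA\le r(m+1)n\quad\text{and}\quad\deg_YA\le rm.
\end{equation}

\begin{lemma}
\label{lem:relation}
Suppose Lemma \ref{lem:independent} applies with $t=p+q$. There is a positive
integer $g\le D^{O(1)}$ with the following property. For all integers
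$\ell\ge1$ and $1\le i\le r$ there are $A_0,\ldots,A_g\in\cE(g\ell,1)$, not all
zero, such that
\begin{equation}
\label{eq:relation}
A_0+A_1Y_i^\ell+\cdots+A_gY_i^{g\ell}=0\quad\text{on }V_0\times W_0.
\end{equation}
The tuple of all their coefficients has height at most $D^{O(1)}\ell nH$.
\end{lemma}
\begin{proof}
Put $m=g\ell$. We apply Lemma \ref{lem:elimination}(i) to the left-hand side of
(\ref{eq:relation}), with $e=r(m+1)n$, $e'=(r+1)m$, and $H'=nH$. This gives at
most $D^{O(1)}(m+1)^{p+q}n^p$ linear equations, where the exponent does not
depend on $g$ or $\ell$. Each unknown multiplies a single monomial, so the
matrix has height at most $D^{O(1)}mnH$. By (\ref{eq:dimE}) the number $N$ of
unknowns is at least $(g+1)(m+1)^{p+q}n^p$, and $\log N=O(mn)$. For a suitable
$g\le D^{O(1)}$ there are at least twice as many unknowns as equations, and we
conclude by Lemma \ref{lem:siegel}.
\end{proof}

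\section{Estimates for Derivatives and Multiplicities}
\label{sec:multiplicity}

We will differentiate only along $V_0$. Its chart is regular at $x$, so $V_0$
is smooth at $x$ with local parameters $T_i=X_i/x_i-1$ for $i\in I$. Let
$X_j=x_j\xi_j$ be the expansion of the $j$-th coordinate. Thus
$\xi_j\in\Qbar[[T]]$ has constant term $1$. If a polynomial vanishes on $V_0$,
then it vanishes at $x\xi=(x_1\xi_1,\ldots,x_r\xi_r)$. The \emph{order} of a
power series is the least total degree of a term, and the order of $0$ is
infinite. If $p=0$, then $\Qbar[[T]]$ is to be read as $\Qbar$.

The following is the easy, non-singular case of Eisenstein's Theorem.

\begin{lemma}
\label{lem:expansion}
There are real numbers $R_v\ge1$, almost all equal to $1$, with
\begin{equation*}
\sum_v\omega_v\log R_v\le D^{O(1)}(H+h(x))
\end{equation*}
and with the following property. If $\alpha\in\IZ^r$ has non-negative entries,
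then the coefficient of $T^\tau$ in $\xi^\alpha$ lies in $K$ and has absolute
value at most $\delta_v(2)^{|\alpha|}R_v^{|\tau|}$ at $v$.
\end{lemma}
\begin{proof}
Let $j\notin I$. We substitute $X_i=x_i(1+T_i)$ for $i\in I$ and $X_j=x_j(1+U)$
in $P_j$. The resulting polynomial has no constant term, and its coefficient of
$U$ is non-zero. Dividing by this coefficient gives a polynomial $U-G_j(T,U)$
of height at most $D^{O(1)}(H+h(x))$. Each monomial in $G_j$ is divisible by
some $T_i$ or by $U^2$. Hence $\xi_j-1$ is the $T$-adic limit of the sequence
given by $U_0=0$ and $U_{k+1}=G_j(T,U_k)$.

We put $\gamma_v=\prod_{j\notin I}\max\{1,\|G_j\|_v\}$ and $R_v=\gamma_v^2$.
For a series $U=\sum_\tau u_\tau T^\tau$ let $N_v(U)$ be the sum of all
$|u_\tau|_vR_v^{-|\tau|}$ if $v$ is infinite, and their supremum if $v$ is
finite. Then $N_v$ is submultiplicative. If $N_v(U_k)\le\gamma_v^{-1}$, then
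$N_v(U_{k+1})\le\|G_j\|_v\gamma_v^{-2}\le\gamma_v^{-1}$. So
$N_v(\xi_j-1)\le1$, and this also holds for $j\in I$. Therefore,
$N_v(\xi^\alpha)\le\delta_v(2)^{|\alpha|}$.
\end{proof}

In the next lemma it is essential that the coefficient of $h(x)$ does not
depend on $m$.

\begin{lemma}
\label{lem:coefficients}
Let $A\in\cE(m,k)$ and let $z=(z_1,\ldots,z_r)$ be a tuple of variables. Then
\begin{equation}
\label{eq:expandA}
A(x\xi,y/z)=(y/z)^{m\one}\sum_\tau b_\tau(z)T^\tau
\end{equation}
with polynomials $b_\tau\in K[z]$ of degree at most $rm$. If $|\tau|\le n/k$,
then $\|b_\tau\|_v\le C_v|A|_v$. Here the $C_v\ge1$ are independent of $A$ and
$\tau$, and
\begin{equation}
\label{eq:sumC}
\sum_v\omega_v\log C_v\le D^{c_1}\left(\frac{nh(x)}{k}+mnH\right).
\end{equation}
\end{lemma}
\begin{proof}
As $y=x^n$, the monomial $X^{n\alpha+\beta}Y^{m\one-\alpha}$ takes the value
$(y/z)^{m\one}z^\alpha x^\beta\xi^{n\alpha+\beta}$ at $(x\xi,y/z)$. This gives
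(\ref{eq:expandA}). By (\ref{eq:dimE}), (\ref{eq:degE}), and Lemma
\ref{lem:expansion} we may take
\begin{equation*}
C_v=\delta_v\bigl((m+1)^rn^r2^{r(m+1)n}\bigr)\max\{1,|x|_v\}^{rn/k}R_v^{n/k}.
\qedhere
\end{equation*}
\end{proof}

The next two lemmas do not refer to the standard setting. They show that a
polynomial of controlled size can vanish to high order only at a point that
satisfies a small equation. For a non-zero polynomial $F$ we abbreviate
$\sigma(F)=\deg F+\hp(F)/H$.

\begin{lemma}
\label{lem:oneblock}
Let $0\le p\le r$ and $x\in\Qbar^p$. Let $F\in\Qbar[X_1,\ldots,X_p]$ be
non-zero with $F(x)=0$ and $\sigma(F)\le D\ord_xF$. There is a non-zero
$R\in\Qbar[X_1,\ldots,X_p]$ with $R(x)=0$ and $\sigma(R)\le D^{O(1)}$.
\end{lemma}
\begin{proof}
We use induction on $p$; the hypothesis cannot hold for $p=0$. Let $F_i$ be the
irreducible factors of $F$, repeated according to multiplicity. Lemma
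\ref{lem:basic}(ii) gives
\begin{equation*}
\sum_i\sigma(F_i)\le(r+1)\sigma(F)\le(r+1)D\sum_i\ord_xF_i.
\end{equation*}
So $\sigma(F_i)\le(r+1)D\ord_xF_i$ for some $i$, and this factor vanishes at
$x$. After replacing $D$ by $(r+1)D$ we may assume that $F$ is irreducible. We
scale it so that one coefficient is $1$. Let $\mu=\ord_xF$. If $\mu=1$ we take
$R=F$, so suppose $\mu\ge2$.

We may assume that $F$ has degree $a\ge1$ in $X_p$. Let
$F'=\partial F/\partial X_p$ and let $G\ne0$ be the resultant of $F$ and $F'$
with respect to $X_p$. It is a determinant with $2a-1$ rows, each of norm at
most $\delta_v(\deg F)\|F\|_v$. Hence
\begin{equation}
\label{eq:sigmaG}
\sigma(G)\le2(r+2)a\sigma(F)\le2(r+2)aD\mu.
\end{equation}

We now bound the order of $G$ at $x'=(x_1,\ldots,x_{p-1})$ from below. The
resultant does not change when $X_p$ is translated, so we may write the
Sylvester matrix in powers of $X_p-x_p$. Its rows represent multiples of $F$
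and $F'$, which have order at least $\mu-1$ at $x$. So the entries in the
column of $(X_p-x_p)^j$ have order at least $\mu-1-j$ at $x'$. Put
$s=\min\{a,\mu-1\}$. Then $s\ge a/(2D)$ since $a\le D\mu$. Therefore,
\begin{equation*}
\ord_{x'}G\ge\sum_{j=0}^{s-1}(\mu-1-j)\ge\frac{s\mu}{2}\ge\frac{a\mu}{4D}>0.
\end{equation*}
With (\ref{eq:sigmaG}) we get $\sigma(G)\le8(r+2)D^2\ord_{x'}G$, and the
induction hypothesis applies to $G$.
\end{proof}

\begin{lemma}
\label{lem:twoblocks}
There is $c_0$ with the following property. Let $0\le p,q\le r$, let
$(x,y)\in\Qbar^p\times\Qbar^q$, and let $\mu\ge D^{c_0}$ be real. Suppose
$F\in\Qbar[X_1,\ldots,X_p,Y_1,\ldots,Y_q]$ is non-zero with
\begin{equation*}
\deg_XF\le D\mu,\quad\deg_YF\le D,\quad\hp(F)\le D\mu H,\quad\text{and}\quad
\ord_xF(X,y)\ge\mu.
\end{equation*}
Then a non-zero polynomial $R$ of degree at most $D^{c_0}$ vanishes at $(x,y)$,
where either $R$ involves only $X$ and $\hp(R)\le D^{c_0}H$, or $R$ involves
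only $Y$ and $\hp(R)\le D^{c_0}\mu H$.
\end{lemma}
\begin{proof}
We use induction on $q$. Write $F=F_0F_1\cdots F_s$, where $F_0$ involves only
$X$ and the other factors are irreducible and involve $Y$. Then $s\le D$. So
one of these factors, say $E$, satisfies $\ord_xE(X,y)\ge\mu/(2D)$. By Lemma
\ref{lem:basic}(ii) we have $\hp(E)\le D^{O(1)}\mu H$.

If $E=F_0$, which is the case when $q=0$, we apply Lemma \ref{lem:oneblock}. If
$E$ involves only $Y$, then $E(y)=0$ and we take $R=E$.

Otherwise we may suppose that the irreducible polynomial $E$ involves both
$X_1$ and $Y_q$. It does not divide $E'=\partial E/\partial X_1$. So the
resultant $G$ of $E$ and $E'$ with respect to $Y_q$ is non-zero. It lies in the
ideal generated by $E$ and $E'$, hence
\begin{equation*}
\ord_xG(X,y_1,\ldots,y_{q-1})\ge\frac{\mu}{2D}-1\ge\frac{\mu}{4D}
\end{equation*}
if $\mu\ge4D$. As $G$ is a determinant with at most $2D$ rows, we have
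$\deg_XG\le2D^2\mu$, $\deg_YG\le2D^2$, and $\hp(G)\le D^{O(1)}\mu H$. We apply
the induction hypothesis to $G$, with $\mu/(4D)$ in place of $\mu$ and
$D^{O(1)}$ in place of $D$.
\end{proof}

We return to the standard setting and deduce our multiplicity estimate.

\begin{lemma}
\label{lem:zero}
For each integer $c\ge1$ there is an effectively computable $c'$, depending
only on $r$ and $c$, with the following property. Suppose $\lambda\ge c'$ and
$n\ge D^{c'}$. If $A\in\Qbar[X,Y]$ does not vanish identically on
$V_0\times W_0$ and
\begin{equation*}
\deg_XA\le D^cn,\quad\deg_YA\le D^c,\quad\hp(A)\le D^cnH,
\end{equation*}
then the power series $A(x\xi,y)$ has order less than $n/D^c$.
\end{lemma}
\begin{proof}
Suppose the order is at least $\mu=n/D^c$. Let $F\in\Qbar[X_I,Y_J]$ be given by
Lemma \ref{lem:elimination}(ii) with $H'=nH$. Then $F(x\xi,y)$ is a multiple of
$A(x\xi,y)$ in $\Qbar[[T]]$. So $F(X_I,y_J)$ has order at least $\mu$ at $x_I$.
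If $c'$ is large, then $F$ satisfies the hypotheses of Lemma
\ref{lem:twoblocks} with $D_1=D^{2c+O(1)}$ in place of $D$.

We obtain a non-zero $R$ of degree at most $D_1^{c_0}$. Either it is a
polynomial in $X_I$ that vanishes at $x$ with $\hp(R)\le D_1^{c_0}H$, or it is
a polynomial in $Y_J$ that vanishes at $y$ with $\hp(R)\le D_1^{c_0}nH$. But
$I$ is $(D^\lambda,H)$-free on $\{x\}$ and $J$ is $(D^\lambda,nH)$-free on
$\{y\}$. This is a contradiction once $D^{c'}\ge D_1^{c_0}$.
\end{proof}

\section{Proof of the Height Bounds}

\begin{lemma}
\label{lem:main}
There is $c_2$ with the following property. In the standard setting, suppose
that Lemma \ref{lem:independent} applies with $t=p+q$. If $\lambda\ge c_2$ and
$n\ge D^{c_2}$, then $h(x)\le D^{c_2}H$.
\end{lemma}
\begin{proof}
We choose $i$ with $h(x_i)\ge h(x)/r$ and put $\ell=2rD^{c_1}$, where $c_1$ is
as in (\ref{eq:sumC}). Let $A_0,\ldots,A_g$ be given by Lemma
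\ref{lem:relation}. Then $m=g\ell\le D^{O(1)}$, and the tuple of all their
coefficients has height at most $D^{O(1)}nH$. Let $b_{j\tau}$ be the
polynomials attached to $A_j$ in (\ref{eq:expandA}).

Some $A_j$ is non-zero, and so it does not vanish identically on
$V_0\times W_0$. By (\ref{eq:degE}) it satisfies the bounds in Lemma
\ref{lem:zero} for some $c=O(1)$. If $c_2$ is large, we conclude that
$b_{j\tau}(\one)\ne0$ for some $\tau$ with $|\tau|<n$.

We substitute $(X,Y)=(x\xi,y)$ in (\ref{eq:relation}) and take the coefficient
of $T^\tau$. This gives
\begin{equation*}
b_{0\tau}(\one)+b_{1\tau}(\one)y_i^\ell+\cdots+b_{g\tau}(\one)y_i^{g\ell}=0.
\end{equation*}
So $y_i^\ell=x_i^{\ell n}$ is a root of a non-zero polynomial. By Lemma
\ref{lem:coefficients} with $k=1$, this polynomial has projective height at
most $D^{c_1}nh(x)+D^{O(1)}nH$. Lemma \ref{lem:basic}(i) now yields
\begin{equation*}
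2D^{c_1}nh(x)\le\ell nh(x_i)\le D^{c_1}nh(x)+D^{O(1)}nH.
\end{equation*}
The lemma follows on dividing by $n$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:isolated} and \ref{thm:oa}]
We put $H=1+H_V+H_W/n$ and $\lambda=\max\{\lambda_0,2c_2+2\}$. By Lemma
\ref{lem:locus}(i) we are in the standard setting for some $D$ with
$d\le D\le d^{O(1)}$. Since $H_V\le H$ and $H_W\le nH$, Lemma
\ref{lem:locus}(ii) gives $V_0\subset V$ and $W_0\subset W$.

In Theorem \ref{thm:oa} we have $q\le\dim W\le r-\dim V$. So case (b) of Lemma
\ref{lem:independent} holds with $t=p+q$. If $\kappa$ is large, then
$n\ge d^\kappa\ge D^{c_2}$, and Lemma \ref{lem:main} gives
(\ref{eq:mainbound}).

In Theorem \ref{thm:isolated} case (a) of Lemma \ref{lem:independent} holds. If
$n\ge D^{c_2}$ we conclude by Lemma \ref{lem:main} again. If $n<D^{c_2}$, then
$[n]^{-1}(W)$ is of type $(dn,H_W)$ and hence of type
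$(D^{\lambda/2},D^{\lambda/2}H)$. It therefore contains $V_0$. As $x$ is
isolated in $V\cap[n]^{-1}(W)$ we must have $V_0=\{x\}$, so $I$ is empty. Each
$x_j$ is then a root of the univariate polynomial $P_j$ from the chart, and
Lemma \ref{lem:basic}(i) gives $h(x)\le r(2DH+\log2)$.
\end{proof}

We deduce Corollary \ref{cor:components} by slicing. Let $Z$ be an irreducible
component of (\ref{eq:intersection}) of dimension $s$. We may assume that
$X_1,\ldots,X_s$ are algebraically independent on $Z$. There is a dense open
$U\subset Z$ that meets no other component and on which the projection to these
coordinates has finite fibers. The image of any non-empty open subset of $U$
contains a non-empty open subset of $\Gm^s$, and hence a torsion point. So the
$x\in U$ for which $x_1,\ldots,x_s$ are roots of unity are Zariski dense in
$Z$. Such an $x$ is isolated in $V'\cap[n]^{-1}(W)$, where $V'$ is cut out in
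$V$ by $X_1=x_1,\ldots,X_s=x_s$. This set is again of type $(d,H_V)$, so
Theorem \ref{thm:isolated} applies.

For Corollary \ref{cor:moving} we can compute $d$, $H_V$, and $B\ge1$ such that
$V$ is of type $(d,H_V)$ and each $W_x$ is of type $(d,B(1+h(x)))$. If
$n\ge2Bd^\kappa$, then Theorem \ref{thm:oa} with $W=W_x$ gives
\begin{equation*}
h(x)\le d^\kappa(1+H_V)+\frac{1+h(x)}{2}.
\end{equation*}
Thus $h(x)\le2d^\kappa(1+H_V)+1$.

\section{On a Theorem of Bugeaud, Corvaja, and Zannier}

This section contains the proofs of Theorem \ref{thm:gcd} and Corollary
\ref{cor:integers}. We construct an element of $\cE(m,k)$ that vanishes on the
product of $V_0$ with the target. One of its Taylor coefficients at $(x,y)$ is
non-zero, and this coefficient is small at every place where $y$ is close to
the target.

\begin{lemma}
\label{lem:gcd}
There is an effectively computable $c_3$, depending only on $r$, with the
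following property. In the standard setting, let $W'\subset\Gm^r$ be
irreducible and closed with a $(D,nH)$-chart. Suppose that Lemma
\ref{lem:independent} applies with $t>p+\dim W'$. If $\lambda\ge c_3$ and
$n\ge D^{c_3}$, then
\begin{equation*}
\hgcd(y,W')\le D^{-r-2}nh(x)+D^{c_3}nH.
\end{equation*}
\end{lemma}
\begin{proof}
We put $k=D^{c_1+r+2}$. By Lemma \ref{lem:elimination}(i) and (\ref{eq:degE}),
an element of $\cE(m,k)$ vanishes on $V_0\times W'$ if its coefficients satisfy
a certain system of at most $D^{O(1)}(m+1)^{t-1}n^p$ linear equations. The
matrix of this system has height at most $D^{O(1)}mnH$. By (\ref{eq:dimE})
there are at least twice as many unknowns as equations for a suitable
$m\le D^{O(1)}$. So Lemma \ref{lem:siegel} gives a non-zero $A\in\cE(m,k)$ that
vanishes on $V_0\times W'$, with $h(A)\le D^{O(1)}nH$.

The polynomial $A$ does not vanish identically on $V_0\times W_0$. We apply
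Lemma \ref{lem:zero} with some $c=O(1)$ for which $D^c\ge k$. In the notation
of (\ref{eq:expandA}), it shows that $b_\tau(\one)\ne0$ for some $\tau$ with
$|\tau|<n/k$.

We enlarge $K$ so that $W'$ is defined over it. Let $v$ be a place of $K$, let
$w\in W'(\overline{K_v})$, and put $z=y/w$. Each coefficient of the series
$A(x\xi,Y)$ is a polynomial in $Y$ that vanishes on $W'$. Hence $A(x\xi,w)=0$
and $b_\tau(z)=0$. If $\eta=\max_i|z_i-1|_v$ is at most $1$, then
$|z^\alpha-1|_v\le\delta_v(2^{rm})\eta$ for each monomial $z^\alpha$ in
$b_\tau$. Therefore,
\begin{equation*}
|b_\tau(\one)|_v=|b_\tau(\one)-b_\tau(z)|_v\le\delta_v(2^{rm})\|b_\tau\|_v\,\eta.
\end{equation*}
In any case $|b_\tau(\one)|_v\le\|b_\tau\|_v$. We take the infimum over $w$ and
use Lemma \ref{lem:coefficients} to find
\begin{equation*}
|b_\tau(\one)|_v\le\delta_v(2^{rm})C_v|A|_v\min\{1,\dist_v(y,W')\}.
\end{equation*}
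The product formula and (\ref{eq:sumC}) give
\begin{equation*}
\hgcd(y,W')\le rm\log2+D^{c_1}\left(\frac{nh(x)}{k}+mnH\right)+h(A).
\end{equation*}
The lemma follows from our choice of $k$ and the bounds for $m$ and $h(A)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gcd}]
By B\'ezout's inequality \cite[Example 12.3.1]{Fulton}, $W$ has at most $d^r$
irreducible components. The distance to $W$ is the least distance to a
component. So it is enough to show $\hgcd(x^n,W')\le\epsilon d^{-r}nh(x)$ for
each component $W'$.

We put $y=x^n$, $H=1+H_V+H_W/n$, and $\lambda=\max\{\lambda_0,c_2,c_3\}$. By
Lemma \ref{lem:locus}(i) there is an integer $D$ with
$d/\epsilon\le D\le(d/\epsilon)^{O(1)}$ that is $\lambda$-stable for the three
pairs
\begin{equation*}
(\{x\},H),\quad(\{y\},nH),\quad\text{and}\quad(W',nH).
\end{equation*}
The first two pairs place us in the standard setting, with $V_0\subset V$. The
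variety that Lemma \ref{lem:locus}(ii) attaches to the third pair is
irreducible and lies between $W'$ and $W$. So it equals $W'$, which thus has a
$(D,nH)$-chart.

If $\kappa$ is large, then our hypotheses imply
\begin{equation*}
n\ge D^{c_2+c_3}\quad\text{and}\quad h(x)\ge D^{c_2+c_3+r+2}H.
\end{equation*}
Case (b) of Lemma \ref{lem:independent} holds. If we had $q\le r-\dim V$, then
$t=p+q$, and Lemma \ref{lem:main} would give the contradiction
$h(x)\le D^{c_2}H$. Hence $t=p+r-\dim V>p+\dim W'$. Lemma \ref{lem:gcd} now
yields
\begin{equation*}
\hgcd(y,W')\le2D^{-r-2}nh(x)\le\epsilon d^{-r}nh(x).\qedhere
\end{equation*}
\end{proof}

Finally, we prove Corollary \ref{cor:integers}. Let $V$ be the hypersurface
$1+X_1+\cdots+X_{r-1}=X_r$ and let $W$ be the unit element. Both are of type
$(2,0)$. The point $x=(a_1,\ldots,a_{r-1},b)$ lies on $V$ and has height
$\log b$. An anomalous subvariety of a hypersurface is a coset. So if $x$ were
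not in $V^{\oa}$, there would be a non-zero $\alpha\in\IZ^r$ with
\begin{equation*}
1+a_1t^{\alpha_1}+\cdots+a_{r-1}t^{\alpha_{r-1}}=bt^{\alpha_r}
\end{equation*}
identically in $t$. No cancellation can occur on the left, so all exponents
would be $0$. Therefore, $x\in V^{\oa}$, and the corollary follows from Theorem
\ref{thm:gcd}.

\end{document}
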